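\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem*{Thms}{Theorems}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{Def}{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cC{{\mathcal C}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\x{{\mathbf x}}
\def\Gr{\operatorname{Gr}}
\def\ev{\operatorname{ev}}

\title[Fundamental Groups of Symplectic 4-Manifolds]{Gromov--Taubes Invariants, Covering Spaces, and Fundamental Groups of Symplectic 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Gompf showed that every finitely presented group is the fundamental group of a closed symplectic 4-manifold. We prove a Lefschetz hyperplane theorem, with explicit genus, for symplectic 4-manifolds with $b_1=0$ and $b^+=1$. It follows that when $b^-\leq 8$ the fundamental group is generated by 30 elements; there is no bound when $b^-=9$. When the canonical class is torsion, we show that the fundamental group is generated up to index two by two symplectic tori, even after one of them is replaced by an arbitrary finite cover. Thus it has no infinite torsion or hyperbolic quotient, and the manifold is homeomorphic to the Enriques surface as soon as one primitive symplectic torus has finite image in the fundamental group. Residual finiteness is not assumed.
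\end{abstract}
\maketitle

\section{Introduction}

Every finitely presented group is the fundamental group of a closed symplectic 4-manifold (\cite{Gompf}). Donaldson's construction (\cite{Donaldson}) provides a connected symplectic surface $C$ in any such manifold $X$ for which $\pi_1(C)\to\pi_1(X)$ is onto. We will say that such a surface {\em carries} $\pi_1(X)$. The construction is asymptotic, and gives no bound on the genus of $C$. It therefore does not restrict $\pi_1(X)$, even if $X$ has the homology and canonical class of a familiar complex surface.

This is an obstacle to classifying the {\em symplectic Calabi--Yau} 4-manifolds, meaning here those whose canonical class $K$ is torsion. Baykur, Hayano, and Monden constructed simply connected examples from Lefschetz pencils (\cite{Unchaining}), and Fuller proved that these are diffeomorphic to K3 (\cite{Fuller}). For an arbitrary example much less has been established.

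\begin{Thms}[\cite{MorganSzabo}, \cite{Bauer}, \cite{Li}]
Let $X$ be a closed symplectic 4-manifold with torsion canonical class.
\begin{itemize}
\item[(a)] If $X$ is simply connected, it is homeomorphic to K3.
\item[(b)] In all cases $b^+(X)\leq 3$. If $b_1(X)=0$, then $X$ has the rational homology of K3 or of the Enriques surface.
\end{itemize}
\end{Thms}

Applied to finite covers, these results control the finite quotients of $\pi_1(X)$. They leave open the possibility of an infinite group with almost no finite quotients (see \cite{FriedlVidussi}). Our first theorem concerns the whole group. For $A\in H_2(X;\Z)$, put
\[
g(A)=1+\tfrac12(A^2+K\cdot A), \qquad d(A)=\tfrac12(A^2-K\cdot A).
\]

\begin{Thm}\label{main}
Let $(X,\omega)$ be a closed minimal symplectic 4-manifold with $b_1=0$ and $b^+=1$ which is not rational. If $d(A)>0$ and $\omega\cdot A>\omega\cdot K$, then $A$ is represented by a connected embedded symplectic surface, of genus $g(A)$, which carries $\pi_1(X)$.
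\end{Thm}

Since $A$ need not be large, we obtain a universal bound.

\begin{Cor}\label{rank}
Let $X$ be a closed symplectic 4-manifold with $b_1=0$, $b^+=1$, and $b^-\leq 8$. Then $\pi_1(X)$ is generated by $30$ elements. If $X$ is minimal and not rational, then $\pi_1(X)$ is carried by a symplectic surface of genus
\[
g=\begin{cases} 15 & \textit{if}\ \ b^-=0\\ 13-b^- & \textit{if}\ \ 1\leq b^-\leq 8.\end{cases}
\]
\end{Cor}

This applies, for example, to every symplectic 4-manifold with the rational homology of $\mathbb{CP}^2$ or $S^2\times S^2$. For complex surfaces the existence of a bound follows from the boundedness of surfaces of general type (\cite{Gieseker}). For smooth 4-manifolds there is none, as connected sums with rational homology spheres show. The hypothesis $b^-\leq 8$ is sharp: performing $r$ logarithmic transforms of multiplicity two on $E(1)$ gives a K\"ahler surface with $b^+=1$, $b^-=9$, and $H_1\cong(\Z/2)^{r-1}$.

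The Calabi--Yau case also has $b^-=9$, but here we can say considerably more. Call $X$ a {\em symplectic homology Enriques surface} if $b_1=0$, $b^+=1$, and $K$ is torsion. Theorem~\ref{main}, applied to a class of square two, shows that $\pi_1(X)$ is carried by a surface of genus two. The next theorem splits such a surface into two tori, and allows one of them to be unwrapped at will. A class or a surface is called {\em primitive} if it is indivisible in $H_2(X;\Z)$ modulo torsion.

\begin{Thm}\label{tori}
Every symplectic homology Enriques surface $X$ contains primitive embedded symplectic tori. For any such torus $F$, there is an embedded symplectic torus $F'$, meeting $F$ transversely in a single point $p$, with the following property. For every finite index subgroup $\Lambda'\subset\pi_1(F,p)$, the images of $\Lambda'$ and $\pi_1(F',p)$ generate a subgroup of index at most two in $\pi_1(X,p)$.
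\end{Thm}

\begin{Cor}\label{enriques}
Let $X$ be a symplectic homology Enriques surface.
\begin{itemize}
\item[(a)] No infinite quotient of $\pi_1(X)$ is a torsion group or a hyperbolic group.
\item[(b)] $X$ is homeomorphic to the Enriques surface if and only if $\pi_1(F)\to\pi_1(X)$ has finite image for some primitive embedded symplectic torus $F$. This holds in particular if $\pi_1(X)$ is a torsion group or is hyperbolic.
\end{itemize}
\end{Cor}

These results fall short of a classification of symplectic Calabi--Yau 4-manifolds. We do not prove that $\pi_1(X)$ is always finite in Corollary~\ref{enriques}, and we do not determine the diffeomorphism type. The method does not apply to manifolds with the rational homology of K3, where the curve counts we use vanish.

The proof of Theorem~\ref{main} sorts the curves counted by Taubes' Gromov invariant according to the subgroups they determine. Wall crossing shows that the total number is odd. Those belonging to a proper subgroup lift to a cover, and there the count is even for one of two reasons: a finite cover has $b^+>1$, while in an infinite cover a point constraint can be moved out of reach. Theorem~\ref{tori} comes from moving the constraint onto a lift of $F$, and computing with a form of Abel's theorem. The use of finite covers to raise $b^+$ goes back to Kotschick, Morgan, and Taubes (\cite{KMT}). The argument for infinite covers is modelled on the algebraic theory of fundamental groups of moving curves (\cite{Nori}, \cite{Kollar}), and is related to Pieloch's work on rationally connected symplectic manifolds (\cite{Pieloch}).

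Section~\ref{sec:curves} collects what we need about pseudoholomorphic curves, and Section~\ref{sec:Gr} does the same for Gromov--Taubes invariants. Theorem~\ref{main} and Corollary~\ref{rank} are proved in Section~\ref{sec:proof}. Theorem~\ref{tori} and Corollary~\ref{enriques} are proved in Section~\ref{sec:tori}.

\section{Pseudoholomorphic Curves}\label{sec:curves}

Let $(X,\omega)$ be a closed connected symplectic 4-manifold, and $J$ a compatible almost complex structure. We identify homology and cohomology by Poincar\'e duality. Covers of $X$ are connected, and are given the pulled back $\omega$ and $J$.

\begin{Def}
A {\em $J$-curve} is the image of a somewhere injective $J$-holomorphic map from a closed connected Riemann surface. Its {\em genus} is that of the domain. A {\em $J$-cycle} is a finite sum $\sum m_iC_i$ of distinct $J$-curves with positive integer coefficients. A cycle is {\em smooth} if it is a single embedded curve with coefficient one, and {\em degenerate} otherwise.
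\end{Def}

We use the following standard facts (see \cite{McDuffSalamon}, \cite{Wendl}).
\begin{itemize}
\item[(1)] Distinct $J$-curves intersect positively, and an intersection of multiplicity one is transverse. A curve of genus $h$ in class $B$ has $h\leq g(B)$, with equality exactly when it is embedded.
\item[(2)] For generic $J$ all $J$-curves are regular. Those of genus $h$ in class $B$ then form a manifold of dimension $2k$, where
\[
k=h-1-K\cdot B=d(B)-(g(B)-h).
\]
If $J$ is prescribed on a closed set, the same holds for the curves not contained in that set.
\item[(3)] An area bound leaves only finitely many homology classes for a $J$-curve, and so bounds its genus. Gromov compactness therefore applies to cycles of bounded area, also when $J$ varies in a convergent sequence.
\item[(4)] By the monotonicity lemma, the diameter of a $J$-curve in any cover of $X$ is bounded in terms of its area.
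\end{itemize}
We also need one case of the gluing theorem (\cite{Pardon}, Appendix B).
\begin{itemize}
\item[(5)] Suppose two regular embedded $J$-tori of index zero meet in exactly one point, transversely. The stable maps near their union $u_0$ form a disk $\{u_t\}$, and $u_t$ has a smooth domain of genus two for $t\neq0$. The domains form a family, topologically modelled on $xy=t$ near the node, on which evaluation is continuous. Away from the node, $u_t$ varies continuously in the $C^\infty$ topology.
\end{itemize}

\begin{Lem}\label{open}
Suppose $J_k\to J$, and $C_k$ are $J_k$-cycles in class $A$ converging as currents to a smooth $J$-cycle $C$. Then $C_k$ is smooth for large $k$, and the convergence is smooth.
\end{Lem}

\begin{proof}
The area of a curve is bounded below, and $C$ is not a sum of two nonzero cycles. So for large $k$, the cycle $C_k$ is one curve with coefficient one. Its genus is at most $g(A)$. Any stable map limit has $C$ as a component, and $C$ already has genus $g(A)$. Further components would be constant spheres forming trees, which stability excludes.
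\end{proof}

{\bf Degrees modulo two.}
A closed subset $Z$ of a connected $m$-manifold $Y$ will be called {\em thin} if it is covered by countably many smooth images of manifolds of dimension at most $m-2$. A generic path misses $Z$, so $Y\setminus Z$ is connected. Suppose $f$ is a smooth map from an $m$-manifold to $Y$ which is proper over $Y\setminus Z$. Then the parity of $\#f^{-1}(y)$ is the same for all regular values $y\in Y\setminus Z$. We call it the {\em degree} of $f$. It is zero if the image of $f$ is not dense.

\section{Gromov--Taubes Invariants}\label{sec:Gr}

When $d(A)\geq0$, Taubes' invariant $\Gr(A)$ is a weighted count of the $J$-cycles in class $A$ through $d(A)$ points, for generic $J$ and generic points. A smooth cycle has weight $\pm1$. If $\omega\cdot A<0$, then $\Gr(A)=0$. The comparison with Seiberg--Witten theory gives the following two statements.

\begin{Thms}[\cite{Taubes}, \cite{LiLiu}, \cite{KronheimerMrowka}]
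Let $X$ be a closed symplectic 4-manifold.
\begin{itemize}
\item[(a)] {\em (Simple type.)} If $b^+>1$ and $d(A)>0$, then $\Gr(A)=0$.
\item[(b)] {\em (Wall crossing.)} If $X$ is minimal, $b_1=0$, $b^+=1$, and $d(A)\geq0$, then $\Gr(A)+\Gr(K-A)$ is odd.
\end{itemize}
\end{Thms}

A structure pulled back to a cover need not be generic, so we record a weaker condition under which it computes the invariant.

\begin{Lem}\label{count}
Suppose every $J$-cycle in class $A$ through a given set of $d(A)$ points is smooth, and is regular as a solution of the problem with these point constraints. Then the number of these cycles is finite, and is congruent to $\Gr(A)$ modulo two.
\end{Lem}

\begin{proof}
By compactness, Lemma~\ref{open}, and the implicit function theorem, the cycles are finite in number, and correspond bijectively to the cycles for any nearby choice of $J$ and of points. The latter cycles are smooth, and the nearby choice can be made generic.
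\end{proof}

For the rest of the paper $X$ is as in Theorem~\ref{main}. Then $K^2=9-b^-$, and Liu's theorem (\cite{Liu}) gives $K^2\geq0$ and $\omega\cdot K\geq0$. We use the {\em light cone lemma}, which is the Cauchy--Schwarz inequality for a form with $b^+=1$: two real classes with nonnegative squares and nonnegative pairings with $\omega$ have nonnegative product. If both are nonzero, the product vanishes only when they are proportional and of square zero.

\begin{Lem}\label{nef}
A regular $J$-curve in $X$ has genus at least one, and its class $B$ satisfies $B^2\geq0$ and $K\cdot B\geq0$.
\end{Lem}

\begin{proof}
By (1) and (2), both $d(B)$ and $g(B)$ are nonnegative. Since $B^2=d(B)+g(B)-1$, a curve with $B^2<0$ would be an embedded sphere of square $-1$, contrary to minimality. The light cone lemma gives $K\cdot B\geq0$, and (2) then gives $h\geq1$.
\end{proof}

Finally, $1-b_1+b^+=\frac12(\chi+\sigma)$ is multiplicative in finite covers. A cover $\hat X$ of degree $n$ therefore satisfies
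\begin{equation}\label{bplus}
b^+(\hat X)\geq 2n-1.
\end{equation}

\section{The proof of Theorem \ref{main}}\label{sec:proof}

Fix $A$ as in the theorem, write $d=d(A)$, and choose a generic $J$. As $\omega\cdot(K-A)<0$, wall crossing shows that $\Gr(A)$ is odd. In particular $A$ is represented by a $J$-cycle. Lemma~\ref{nef} gives $K\cdot A\geq0$, and so $A^2=2d+K\cdot A>0$.

\subsection{Degenerate cycles}
Let $\cM$ be the space of smooth cycles in class $A$, a manifold of dimension $2d$. Let $\cC$ be the space of tuples $(C,x_1,\ldots,x_d)$ with $C\in\cM$ and $x_i\in C$. It has dimension $4d$, and has an evaluation map $\ev:\cC\to X^d$. Let $Z\subset X^d$ be the set of tuples which lie on a degenerate cycle in class $A$.

\begin{Lem}\label{thin}
The set $Z$ is thin, and $\ev$ is proper over $X^d\setminus Z$.
\end{Lem}

\begin{proof}
Compactness and Lemma~\ref{open} show that $Z$ is closed and that $\ev$ is proper over its complement. Consider a cycle $\sum m_iC_i$ in class $A$, where $C_i$ has class $B_i$ and moves in a family of dimension $2k_i$. We have $0\leq k_i\leq d(B_i)$, and
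\[
d=\sum_i m_i\,d(B_i)+\sum_i\binom{m_i}{2}B_i^2+\sum_{i<j}m_im_j\,B_i\cdot B_j.
\]
All terms are nonnegative, so $\sum k_i\leq d$.

Suppose equality holds. Then each $C_i$ is embedded, and the last two sums vanish. Since $A^2>0$, some $B_i$ has positive square, and its coefficient must be one. By the light cone lemma, $B_i$ would have positive product with the class of any other component. So the cycle is smooth.

Degenerate cycles thus lie in countably many families of dimension at most $2d-2$. Adding $d$ marked points gives families of dimension at most $4d-2$, whose images cover $Z$.
\end{proof}

Choose a regular value $\x=(x_1,\ldots,x_d)\notin Z$ of $\ev$, with the $x_i$ distinct. By Lemma~\ref{count}, the set $S$ of curves in $\cM$ through $\x$ has odd cardinality. Put $\Gamma=\pi_1(X,x_1)$. For $C\in S$, let $H_C\subset\Gamma$ be the image of $\pi_1(C,x_1)$.

\subsection{A Key Lemma}

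\begin{Lem}\label{key}
For every proper subgroup $H\subset\Gamma$, the number of $C\in S$ with $H_C\subset H$ is even.
\end{Lem}

\begin{proof}
Let $(\hat X,\hat x_1)\to(X,x_1)$ be the cover belonging to $H$. By a {\em lift} of $C\in\cM$ we mean a curve in $\hat X$ which projects homeomorphically to $C$. The curves to be counted are those members of $S$ which have a lift through $\hat x_1$, and this lift is unique. We sort them by the class $\hat A\in H_2(\hat X;\Z)$ of the lift, and by the tuple $\hat\x=(\hat x_1,\ldots,\hat x_d)$ of its points over $\x$. It suffices to show that each pair $(\hat A,\hat\x)$ occurs an even number of times.

Fix a pair which occurs. A lift has the same genus and normal bundle as its image, so
\[
\hat A^2=A^2>0, \qquad d(\hat A)=d>0.
\]
Let $\hat\cC$ be the space of lifts in class $\hat A$ of curves in $\cM$, with $d$ marked points. Projection to $\cC$ is a local diffeomorphism. Hence $\hat\cC$ is a manifold of dimension $4d$, and $\hat\x$ is a regular value of the evaluation map $\widehat{\ev}:\hat\cC\to\hat X^d$. We must show that $\widehat{\ev}^{-1}(\hat\x)$ has even cardinality.

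{\em Suppose $H$ has finite index.} Any $J$-cycle in class $\hat A$ through $\hat\x$ pushes forward to a $J$-cycle in class $A$ through $\x$. The latter is smooth, since $\x\notin Z$, so the former is a lift. By Lemma~\ref{count}, the number in question is congruent to $\Gr(\hat A)$, computed on $\hat X$. By (\ref{bplus}) we have $b^+(\hat X)\geq3$, and so $\Gr(\hat A)=0$ by simple type.

{\em Suppose $H$ has infinite index.} The preimage $\hat Z\subset\hat X^d$ of $Z$ is thin. If curves in $\cM$ converge smoothly, then so do lifts of them through a convergent sequence of points. So $\widehat{\ev}$ is proper over $\hat X^d\setminus\hat Z$, and has a degree. Because $\hat A^2>0$, all lifts in class $\hat A$ meet any one of them. They have equal areas, so by (4) they all lie in one compact subset of the noncompact manifold $\hat X$. Since $d>0$, the image of $\widehat{\ev}$ is not dense, and the degree is zero.
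\end{proof}

\subsection{Completing the proof}
Only finitely many subgroups occur as $H_C$. If some proper subgroup occurred an odd number of times, a minimal such subgroup would contradict Lemma~\ref{key}. As $S$ has odd cardinality, $H_C=\Gamma$ for an odd number of $C\in S$. Any of these curves is a surface as required in Theorem~\ref{main}. \qed

\subsection{The proof of Corollary \ref{rank}}
Blowing down preserves $\pi_1$ and lowers $b^-$, and rational manifolds are simply connected. We may thus assume that $X$ is minimal and not rational. Write $n=b^-$. Modulo torsion, $K$ is a characteristic vector of square $9-n>0$ in a unimodular lattice of signature $(1,n)$.

If $n=0$, then $K=3L$ modulo torsion, where $L^2=1$ and $\omega\cdot L>0$. The class $A=K+L$ has $d(A)=2$ and $g(A)=15$, and Theorem~\ref{main} applies.

If $1\leq n\leq8$, we claim there is a class $f$ with $f^2=0$ and $K\cdot f=2$. Granting this, the light cone lemma gives $\omega\cdot f>0$. The class $A=K+f$ has $d(A)=1$ and $g(A)=K^2+4=13-n$, and again the theorem applies.

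If the lattice is even, then $n=1$ and $K=(2,2)$ in a hyperbolic basis, so we take $f=(1,0)$. Otherwise write $K=aL-\sum b_iE_i$ in a diagonal basis, with $a>0$ as small as possible and $b_1\geq\cdots\geq b_n\geq1$. All coefficients are odd. It is enough to show that $a=3$ and $b_1=1$, for then $f=L-E_1$ works. For $n=1$ this follows from $a^2-b_1^2=8$.

For larger $n$ we use reflections in vectors of negative square, which preserve the sign of $a$. If $n=2$, reflection in $L-E_1-E_2$ and the minimality of $a$ give $a\geq b_1+b_2$. By parity $a\geq b_1+b_2+1$, and so
\[
7=K^2\geq 2b_1b_2+2b_1+2b_2+1.
\]
If $n\geq3$, reflection in $L-E_1-E_2-E_3$ gives $a\geq b_1+b_2+b_3$, and so
\[
9-n=K^2\geq2(b_1b_2+b_1b_3+b_2b_3)-(n-3)b_3^2\geq(9-n)b_3^2.
\]
In both cases all $b_i$ equal $1$, and $a=3$. \qed

\section{The proof of Theorem \ref{tori}}\label{sec:tori}

Now let $X$ be a symplectic homology Enriques surface. Since $K$ is torsion, $X$ is minimal and not rational, and its intersection form is even, of signature $(1,9)$. Finite covers of $X$ also have torsion canonical class, and hence $b^+\leq3$. By (\ref{bplus}), every finite index subgroup of $\pi_1(X)$ has index at most two.

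\subsection{The dual tori}
Let $e$ be a primitive class with $e^2=0$ and $\omega\cdot e>0$, and suppose $J$ is such that all curves are regular. In a $J$-cycle in class $e$, the components have nonnegative squares and products, so these all vanish. By the light cone lemma each component is a positive multiple of $e$ modulo torsion. The cycle is therefore one curve with coefficient one. Its genus is at least $1=g(e)$, so it is an embedded torus. Wall crossing and Lemma~\ref{count} show that there are an odd number of these tori. This proves the first assertion of the theorem.

Now let $F$ be any primitive embedded symplectic torus. By adjunction $F^2=0$. Choose a lattice $\Lambda\subset\C$ of covolume $\omega\cdot F$, and a real linear map $\ell:\C\to\R$ with $\ell(\lambda)\notin\Z$ for all nonzero $\lambda\in\Lambda$. The symplectic neighborhood theorem identifies a closed neighborhood of $F$ with
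\[
T=\{(z,w)\in\C^2:|w|\leq\epsilon\}/\Lambda, \qquad \lambda\cdot(z,w)=(z+\lambda,\,e^{2\pi i\ell(\lambda)}w),
\]
where $\C^2$ has its standard symplectic form and $F=\{w=0\}$.

Choose $J$ to be standard on $T$ and generic elsewhere. On a curve contained in $T$, the maximum principle makes $w$ locally constant, and the leaves $\{w=\mathrm{constant}\}$ other than $F$ are planes. So $F$ is the only curve in $T$. The normal bundle of $F$, or of any finite unbranched cover of it, is holomorphically nontrivial of degree zero. It has $H^1=0$, so these tori are regular. Thus all $J$-curves are regular. In particular there are no spheres, and only countably many curves of genus one.

As the intersection form is even and unimodular, there is a class $e$ with $e^2=0$ and $e\cdot F=1$. The light cone lemma gives $\omega\cdot e>0$. Let $F_1,\ldots,F_r$ be the $J$-tori in class $e$. Then $r$ is odd, and each $F_j$ meets $F$ once, transversely.

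\subsection{A period function}
On $T\setminus F$ consider the closed form
\[
\Theta=\frac{1}{2\pi i}\,dz\wedge\frac{dw}{w}.
\]
Since $b_1(X)=0$ and $F$ is not torsion, $H_1(X\setminus F;\C)=0$. By Lefschetz duality, $H^3(X\setminus\operatorname{int}T,\partial T;\C)=0$. So $\Theta$ extends to a closed complex valued 2-form on $X\setminus F$. Let $\beta$ be a cutoff function equal to $1$ outside $T$ and to $0$ near $F$, and for any $J$-cycle $C$ put
\[
\zeta(C)=-\int_C\beta\,\Theta.
\]
This is additive, is continuous under convergence of currents, and vanishes on $F$. Inside $T$ the form $\Theta$ has type $(2,0)$, and so restricts to zero on $J$-curves.

\begin{Lem}\label{abel}
Let $C$ and $C'$ be homologous $J$-curves having intersection number one with $F$. If they meet $F$ at the images of $z,z'\in\C$, then
\[
z-\zeta(C)\equiv z'-\zeta(C')\pmod\Lambda.
\]
\end{Lem}

\begin{proof}
For small $\eta$, the parts of the two curves in $\{|w|\leq\eta\}$ are graphs of holomorphic functions $\phi(w)$ and $\psi(w)$, with $\phi(0)=z$ and $\psi(0)=z'$. Remove these disks from $C'-C$, and insert the annulus
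\[
\{((1-s)\phi(w)+s\psi(w),\,w):0\leq s\leq1,\ |w|=\eta\}.
\]
By Cauchy's formula, the integral of $\Theta$ over the annulus is $z'-z$. We obtain a cycle in $X\setminus F$ with period $z'-z-\zeta(C')+\zeta(C)$. It is null-homologous in $X$. Hence in $X\setminus F$ it is homologous to a rim torus, that is, to the normal circle bundle over a loop $\lambda\in\Lambda=H_1(F)$. The period of that torus is $\pm\lambda$.
\end{proof}

By Lemma~\ref{abel} we can choose $z_j\in\C$ over $F\cap F_j$ so that
\[
z_j-\zeta(F_j)=c
\]
is independent of $j$. Take $0\in F$ as the base point of $\Gamma=\pi_1(X)$. Let $P_j\subset\Gamma$ be the image of $\pi_1(F_j)$, based using the segment from $0$ to $z_j$.

\subsection{Genus two curves in an infinite cover}

\begin{Lem}\label{key2}
Let $H\subset\Gamma$ be a subgroup of infinite index whose preimage $\hat\Lambda$ in $\Lambda=\pi_1(F)$ has finite index. Then the number of $j$ with $P_j\subset H$ is even.
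\end{Lem}

The proof occupies this subsection. Let $\pi:\hat X\to X$ be the based cover belonging to $H$, and let $n=[\Lambda:\hat\Lambda]$. Let $\hat T$ be the component of $\pi^{-1}(T)$ containing the base point. Its core is the compact torus $\hat F=\C/\hat\Lambda$. For an oriented basis $\lambda_1,\lambda_2$ of $\hat\Lambda$, the period of $\Theta$ on the torus $\{w=\epsilon e^{2\pi i\ell(z)}\}\subset\hat T$ is
\[
\tau=\ell(\lambda_2)\lambda_1-\ell(\lambda_1)\lambda_2.
\]
Our choice of $\ell$ ensures that $\tau\notin\hat\Lambda$.

\subsubsection{The moduli space}
Let $\cN$ be the space of $J$-holomorphic maps $u$ from smooth connected genus two surfaces to $\hat X$, up to reparametrization, which meet $\hat F$ and satisfy $[\pi u]=nF+e$. This class has intersection number one with $F$. So $\pi u$ is somewhere injective, and meets $F$ exactly once, transversely. It follows from (2) that $\cN$ is a 2-manifold. The intersection point defines a smooth map $q:\cN\to\hat F$.

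By Lemma~\ref{abel}, the function $q(u)-\zeta(\pi u)\in\C/\hat\Lambda$ is locally constant. Thus
\[
B=\{u\in\cN:\ q(u)=\zeta(\pi u)+c+\tau\ \text{ in }\C/\hat\Lambda\}
\]
is a union of components of $\cN$. Its members have equal areas and meet $\hat F$, so by (4) they stay in a compact subset of $\hat X$. The closure $\bar B$ in the space of stable maps is therefore compact.

The members of $\bar B\setminus B$ have nodal domains. Since there are no $J$-spheres, stability implies that each of their nonconstant components has genus one, and so covers one of the countably many genus one curves in $X$. Consequently the union $Z$ of their images is thin in $\hat X$, and $\zeta$ takes only countably many values on their projections. Moreover, those whose images do not contain $\hat F$ meet $\hat F$ in a countable set altogether.

\subsubsection{The limits containing $\hat F$}
Suppose the image of $u_0\in\bar B$ contains $\hat F$. Subtracting $nF$ from its projection leaves a cycle in class $e$, which is some $F_j$. So the nonconstant components of $u_0$ are $\hat F$ and a torus $\hat F_j$ projecting homeomorphically to $F_j$, each covered once. They account for all of the genus, and stability excludes constant components. The two tori are joined at their unique intersection point $\hat p$.

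Conversely, given any such lift $\hat F_j$ meeting $\hat F$ at $\hat p$, fact (5) provides a disk $\{u_t\}$ about $u_0=\hat F\cup\hat F_j$, with $u_t\in\cN$ for $t\neq0$. We claim that
\begin{equation}\label{limit}
\lim_{t\to0}q(u_t)=\hat p+\tau.
\end{equation}

Choose $\rho$ so small that $\hat F_j$ meets $\{|w|\leq\rho\}\subset\hat T$ in a single graph over the $w$-disk. For small $t$, the curve $u_t$ crosses $\{|w|=\rho\}$ in one loop, which converges smoothly to the corresponding loop of $\hat F_j$. Take the part of $u_t-\hat F_j$ inside this tube. Close it at the outer end by a thin annulus, and modify it near $\hat F$ as in Lemma~\ref{abel}. The result is a cycle in $\hat T\setminus\hat F$, with period $q(u_t)-\hat p+o(1)$ modulo $\hat\Lambda$. It is homologous in $\hat T$ to $\hat F$, so it differs from the torus defining $\tau$ by a rim torus. Its period is thus congruent to $\tau$, which proves (\ref{limit}).

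We also have $\zeta(\pi u_t)\to\zeta(F_j)=z_j-c$. So $u_t$ belongs to $B$ exactly when $\hat p=z_j$ in $\C/\hat\Lambda$. A lift of $F_j$ through this point exists exactly when $P_j\subset H$. Hence the members of $\bar B$ containing $\hat F$ correspond bijectively to the indices counted in Lemma~\ref{key2}.

\subsubsection{The local degree}
Let $u_0=\hat F\cup\hat F_j$ be one of these members, and let $z\in\hat F$ be different from $z_j$ and $z_j+\tau$. The total space $V$ of the family $\{u_t\}$ is a topological 4-manifold. We show that evaluation $V\to\hat X$ has local degree $\pm1$ at the point $z$ of the central fiber.

The component $\hat F$ of that fiber is a locally flat surface in $V$. Near it, the coordinate $w$ pulls back to a continuous section of a flat line bundle. This section vanishes on $\hat F$, and otherwise only at the one point of each $u_t$ which maps to $q(u_t)$. By (\ref{limit}), those points accumulate on $\hat F$ only at $z_j+\tau$. The winding number of $w$ around a small meridian of $\hat F\subset V$ is therefore defined, and constant, along the connected set $\hat F\setminus\{z_j+\tau\}$.

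Since $\tau\notin\hat\Lambda$, this set contains the node $z_j$. There the meridian can be taken in $\hat F_j$, which is transverse to $\hat F$ in $\hat X$. So the winding number is $\pm1$. Near $z$, the curve $u_t$ is a graph $w=s_t(z')$, and evaluation is the map $(t,z')\mapsto(z',s_t(z'))$. Up to sign, its local degree is the winding number of $t\mapsto s_t(z)$ around a small circle, which is the number just computed.

\subsubsection{The count}
The function $u\mapsto\zeta(\pi u)$ extends continuously to $\bar B$. As a map $B\to\C$ it is bounded, and proper over the complement of a countable compact set. So it has degree zero. On $B$ it differs from $q$ by a constant, modulo $\hat\Lambda$. Hence for almost every $z\in\hat F$, the set $q^{-1}(z)\cap B$ consists of an even number of regular points of $q$. Choose such a $z$, different from all $z_j$ and $z_j+\tau$, and lying on no member of $\bar B\setminus B$ except those containing $\hat F$.

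Let $\cC\to B$ be the universal curve. Evaluation $\cC\to\hat X$ is proper over $\hat X\setminus Z$. Its image is bounded and $\hat X$ is noncompact, so its degree is zero. We compute this degree a second time, at a regular value $y\notin Z$ close to $(z,0)$. By compactness, each preimage of $y$ is close to a point over $(z,0)$ on a member of $\bar B$. There are two kinds of such points.

First, there is one on each curve in $q^{-1}(z)\cap B$. At such a point the curve is transverse to $\hat F$ and $q$ is regular, so evaluation is a local diffeomorphism. These contribute an even number of preimages. Second, there is one on each $\hat F\cup\hat F_j$ with $P_j\subset H$. Each has local degree $\pm1$, and contributes an odd number of preimages. The total is even, and Lemma~\ref{key2} follows. \qed

\subsection{Completing the proof}
Fix $N\geq1$, and let $H_j\subset\Gamma$ be generated by $P_j$ and the image of $N!\,\Lambda$. Note that $P_i\subset H_j$ if and only if $H_i\subset H_j$. If some subgroup of infinite index occurred an odd number of times among $H_1,\ldots,H_r$, a minimal such subgroup would contradict Lemma~\ref{key2}. Since $r$ is odd, some $H_j$ has finite index, and hence index at most two.

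One value of $j$ works for infinitely many $N$. Every finite index subgroup of $\Lambda$ contains $N!\,\Lambda$ for all large $N$. So $F'=F_j$ has the property stated in Theorem~\ref{tori}. \qed

\subsection{The proof of Corollary \ref{enriques}}
Let $Q$ be a quotient of $\Gamma$ in which $\pi_1(F)$ has finite image, for some primitive embedded symplectic torus $F$. Apply Theorem~\ref{tori} with $\Lambda'$ the kernel of $\pi_1(F)\to Q$. Then $Q$ is finitely generated and virtually abelian, and so is residually finite. Its finite index subgroups have index at most two. Thus $|Q|\leq2$.

This applies to every torsion quotient of $\Gamma$. A non-elementary hyperbolic group has an infinite torsion quotient (\cite{IvanovOlshanskii}), and an infinite elementary one has subgroups of arbitrarily large finite index. This proves (a).

For (b), suppose $\pi_1(F)$ has finite image in $\Gamma$. Taking $Q=\Gamma$ gives $|\Gamma|\leq2$. The universal cover of $X$ is then closed with trivial canonical class, and so is spin. On the other hand, $X$ has signature $-8$, and is not spin by Rokhlin's theorem. Hence $\Gamma=\Z/2$. Closed oriented smooth 4-manifolds with finite cyclic fundamental group are determined up to homeomorphism by that group, the intersection form, and the $w_2$-type (\cite{HambletonKreck}). These agree for $X$ and the Enriques surface. The converse is immediate, and the last sentence of (b) follows from (a). \qed

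\begin{thebibliography}{99}

\bibitem{Bauer} S. Bauer, {\em Almost complex 4-manifolds with vanishing first Chern class}, J. Differential Geom. 79 (2008).

\bibitem{Unchaining} R. \.{I}. Baykur, K. Hayano, and N. Monden, {\em Unchaining surgery and topology of symplectic 4-manifolds}, arXiv:1903.02906.

\bibitem{Donaldson} S. K. Donaldson, {\em Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

\bibitem{FriedlVidussi} S. Friedl and S. Vidussi, {\em On the topology of symplectic Calabi--Yau 4-manifolds}, J. Topol. 6 (2013).

\bibitem{Fuller} T. Fuller, {\em Unchaining surgery, branched covers, and pencils on elliptic surfaces}, arXiv:2108.04868.

\bibitem{Gieseker} D. Gieseker, {\em Global moduli for surfaces of general type}, Invent. Math. 43 (1977).

\bibitem{Gompf} R. E. Gompf, {\em A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

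\bibitem{HambletonKreck} I. Hambleton and M. Kreck, {\em Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds}, J. Reine Angew. Math. 444 (1993).

\bibitem{IvanovOlshanskii} S. V. Ivanov and A. Yu. Ol'shanskii, {\em Hyperbolic groups and their quotients of bounded exponents}, Trans. Amer. Math. Soc. 348 (1996).

\bibitem{Kollar} J. Koll\'ar, {\em Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem{KMT} D. Kotschick, J. W. Morgan, and C. H. Taubes, {\em Four-manifolds without symplectic structures but with nontrivial Seiberg--Witten invariants}, Math. Res. Lett. 2 (1995).

\bibitem{KronheimerMrowka} P. B. Kronheimer and T. S. Mrowka, {\em The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994).

\bibitem{Li} T.-J. Li, {\em Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006).

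\bibitem{LiLiu} T.-J. Li and A.-K. Liu, {\em The equivalence between SW and Gr in the case where $b^+=1$}, Int. Math. Res. Not. (1999).

\bibitem{Liu} A.-K. Liu, {\em Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).

\bibitem{McDuffSalamon} D. McDuff and D. Salamon, {\em $J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem{MorganSzabo} J. W. Morgan and Z. Szab\'o, {\em Homotopy K3 surfaces and mod 2 Seiberg--Witten invariants}, Math. Res. Lett. 4 (1997).

\bibitem{Nori} M. V. Nori, {\em Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{Pardon} J. Pardon, {\em An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).

\bibitem{Pieloch} A. Pieloch, {\em Fundamental groups of rationally connected symplectic manifolds}, preprint.

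\bibitem{Taubes} C. H. Taubes, {\em Seiberg Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.

\bibitem{Wendl} C. Wendl, {\em Holomorphic curves in low dimensions}, Lecture Notes in Mathematics 2216, Springer, 2018.

\end{thebibliography}

\end{document}
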